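\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.65cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\VdM}{VdM}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Algebraic degree of Tschakaloff and $q$-logarithm values]
{Moment Determinants and the Algebraic Degree of Tschakaloff and $q$-Logarithm Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

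\begin{document}

\begin{abstract}
Let $b$ be an integer with $|b|\ge2$ and let $\alpha$ be a nonzero rational number. We prove that the Tschakaloff value $\sum_{k\ge0}\alpha^kb^{-k(k+1)/2}$ is not algebraic of degree at most three. The earlier results of B\'ezivin, of Choulet, and of Krattenthaler, Rochev, V\"a\"an\"anen and Zudilin stop at degree two. We also prove that $\sum_{k\ge1}1/(b^k-\alpha)$, whenever it is defined, is not algebraic of degree at most two. This strengthens the irrationality theorems of Erd\H{o}s and Borwein.

Both results are special cases of inequalities valid for every algebraic base. It follows that neither the Erd\H{o}s--Borwein constant nor the sum of the reciprocals of the Fibonacci numbers is quadratic, and that Chowla's irrationality conjecture for $\sum_{k\ge1}1/(b^k-1)$ holds for every rational base $b=r/s$ with $r>s^2$. The proofs factor discrete moment determinants through Vandermonde matrices and bound their orders, as functions of the base, at zero, at infinity, and at the roots of unity.
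\end{abstract}

\keywords{Tschakaloff function; $q$-logarithm; Erd\H{o}s--Borwein constant; reciprocal Fibonacci constant; moment determinants; cyclotomic polynomials}
\subjclass[2020]{Primary 11J72; Secondary 11J82, 11C20, 33D15, 42C05}
\maketitle
\tableofcontents

\section{Introduction}

For a complex base $b$ with $|b|>1$, the Tschakaloff function and the $q$-logarithm are
\begin{equation}\label{eq:functions}
T_b(z)\coloneqq\sum_{k=0}^\infty\frac{z^k}{b^{k(k+1)/2}},
\qquad
L_b(z)\coloneqq\sum_{k=1}^\infty\frac{z}{b^k-z}.
\end{equation}
They are among the simplest solutions of linear $q$-difference equations, with $q=1/b$. For an integer base, their values at nonzero rational points are expected to be transcendental. Nesterenko's theorem~\cite{Nesterenko} confirms this for values that reduce to theta constants, such as $T_b(1)$. In general the question is open, and progress is measured by the algebraic degrees that can be excluded.

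Tschakaloff~\cite{Tschakaloff} proved the irrationality of these values of $T_b$ in 1921. B\'ezivin~\cite{Bezivin98} introduced a method based on Hankel determinants and showed that they are not quadratic. Choulet~\cite{Choulet} sharpened the estimates. Krattenthaler, Rochev, V\"a\"an\"anen and Zudilin~\cite{KRVZ} then found large cyclotomic factors of the determinants. This enlarged the range of rational bases and gave non-quadraticity for the $q$-exponential function, but it did not exclude degree three for any base.

Less is known about $L_b$. Erd\H{o}s~\cite{Erdos} proved that $L_b(1)$ is irrational for integers $b\ge2$, and B\'ezivin~\cite{Bezivin88} and Borwein~\cite{Borwein} treated all rational arguments. Chowla's conjecture~\cite{Chowla,Erdos} asserts that $L_b(1)$ is irrational for every rational $b>1$. Andr\'e-Jeannin~\cite{AJ} proved the irrationality of the reciprocal Fibonacci constant $\sum_{k\ge1}1/F_k$, which is a $q$-logarithm value at a quadratic base. Bundschuh and V\"a\"an\"anen~\cite{BV} showed that it does not belong to $\Q(\sqrt5)$. Later work has produced irrationality measures and irrationality results for related series; see \cite{ZudilinLog,KY} and the references there. To our knowledge, it was not known whether this constant, or the Erd\H{o}s--Borwein constant $L_2(1)=\sum_{k\ge1}1/(2^k-1)$, is a quadratic irrational.

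We settle the next degree for both functions. Let $b$ be an integer with $|b|\ge2$ and let $\alpha\ne0$. Theorem~\ref{thm:T} shows that \emph{$\alpha$ and $T_b(\alpha)$ never lie in a common number field of degree at most three}. Theorem~\ref{thm:L} shows that \emph{$\alpha$ and $L_b(\alpha)$ never lie in a common number field of degree at most two}. Both theorems are proved as inequalities for an arbitrary algebraic base. In this form they also cover the Fibonacci constant and new cases of Chowla's conjecture.

One step of our argument for $L_b$ parallels the treatment of mixed-type moment matrices by Ma\~nas~\cite[Proposition~3.4]{Manas}, which builds on the Mellin method of Wolfs~\cite{Wolfs}. There the rational functions that generate the moments are placed over one Pochhammer denominator. The moment matrix then splits into a coefficient matrix, a Vandermonde matrix, and a diagonal matrix. We use a similar splitting on a geometric lattice, with a $q$-Pochhammer denominator. There are now more nodes than rows, so the determinant becomes a sum of Vandermonde terms. A single term dominates this sum, which gives both its size and its nonvanishing. A second expansion, on the reciprocal lattice, shows that the determinant is divisible by a high power of the base. For $T_b$ we use shifted moment minors, like those of the Christoffel chains in \cite[Section~7]{Manas}, but with a negative shift proportional to the size of the minor. This shift is what excludes degree three.

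The arithmetic use of such determinants is due to B\'ezivin~\cite{Bezivin98}; see also Zudilin~\cite{ZudilinDet,ZudilinLog}. The removal of cyclotomic factors comes from \cite{KRVZ}, as do the cyclotomic exponents for $T_b$, of which we give a short proof. Hankel determinants with a rational weight having many poles, estimated one prime at a time, also underlie Fauzan's recent work on $\zeta(5)$~\cite{Fauzan}. Our determinant for $L_b$ is a $q$-series relative of that construction. No theorem from these papers is assumed in the proofs.

Section~\ref{sec:general} contains three lemmas on determinants and a criterion that turns their estimates into a lower bound for the degree. Sections~\ref{sec:T} and~\ref{sec:L} apply the criterion to $T_b$ and $L_b$. Section~\ref{sec:special} treats particular constants, rational bases, and two exact examples.

\subsection{Pochhammer, valuation and height notation}

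Throughout, $|b|>1$ and $q=1/b$. We put $x_+\coloneqq\max(x,0)$ and
\[
(x;q)_N\coloneqq\prod_{j=0}^{N-1}(1-q^jx),
\qquad
\VdM(x_1,\ldots,x_N)\coloneqq\prod_{i<j}(x_j-x_i).
\]
Rows and columns of $N\times N$ matrices are indexed by $0,\ldots,N-1$. We abbreviate $V_N(y)\coloneqq\VdM(1,y,\ldots,y^{N-1})$. Taking the larger term out of each factor gives
\begin{equation}\label{eq:V-size}
|V_N(q)|=|b|^{-N^3/6+O(N^2)},
\qquad
|V_N(b)|=|b|^{N^3/3+O(N^2)}.
\end{equation}
Implied constants may depend on all fixed parameters, but not on $N$.

The indeterminates $y,z,X$ stand for the base, the argument, and the value of the function. Let $\Phi_d=\Phi_d(y)$ be the $d$-th cyclotomic polynomial, of degree $\varphi(d)$, and set
\[
\mathcal R\coloneqq\Z[z,z^{-1},X],
\qquad
\mathcal S\coloneqq\mathcal R[y,\Phi_1^{-1},\Phi_2^{-1},\ldots]\subset\mathcal R[[y]].
\]
For $Q\in\mathcal S$, we write $\deg_yQ$ for its degree as a rational function of $y$, $\ord_yQ$ for its order at $y=0$, and $\ord_{\Phi_d}Q$ for the exponent of $\Phi_d$ in $Q$.

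To prove $\ord_{\Phi_d}Q\ge m$, it suffices to fix a primitive $d$-th root of unity $\zeta$ and to show that
\begin{equation}\label{eq:local-test}
Q(\zeta\e^{\varepsilon},z,X)\in\varepsilon^m\C[[\varepsilon]]
\qquad\text{for all }z,X\in\C\text{ with }0<|z|<1.
\end{equation}
Indeed, $\Phi_d$ is irreducible, and each coefficient of the expansion in $\varepsilon$ is a polynomial in $z,z^{-1},X$. We shall also use
\[
\sigma_d(m)\coloneqq\sum_{i=0}^{m-1}\Bigl\lfloor\frac id\Bigr\rfloor=\sum_{k\ge1}(m-kd)_+ .
\]

Number fields are subfields of $\C$. At a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and let $n_v$ be the local degree. The absolute logarithmic height is defined by
\[
[K:\Q]\,h(b)=\sum_vn_v\log^+|b|_v .
\]
In particular, $h(r/s)=\log|r|$ for coprime integers with $|r|>s\ge1$.

\section{General moment determinants and a degree criterion}\label{sec:general}

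\subsection{Moment determinants on a geometric lattice}

The first lemma gives a condition under which a moment determinant is close to the product associated with its first $N$ nodes.

\begin{lemma}[Dominant Vandermonde term]\label{lem:dominant}
Let $w_0,w_1,\ldots$ be nonzero complex numbers such that
\begin{equation}\label{eq:ratio}
\Bigl|\frac{w_{k+1}}{w_k}\Bigr|\,|q|^{2(N-1-k)_+}\le\frac{(1-|q|)^2}{5},
\qquad k\ge0.
\end{equation}
Then
\[
\det\Bigl[\sum_{k\ge0}w_kq^{k(i+j)}\Bigr]_{i,j=0}^{N-1}
=(1+\theta)\,V_N(q)^2\prod_{k=0}^{N-1}w_k,
\qquad|\theta|\le\frac13 .
\]
\end{lemma}

\begin{proof}
The series $\sum|w_k|$ converges by \eqref{eq:ratio}. By the Cauchy--Binet formula, the determinant equals
\[
\sum_{k_0>\cdots>k_{N-1}\ge0}\VdM(q^{k_0},\ldots,q^{k_{N-1}})^2\prod_{t=0}^{N-1}w_{k_t}.
\]
Write $k_t=N-1-t+\lambda_{t+1}$, where $\lambda$ is a partition. The Vandermonde determinant is then $\pm V_N(q)s_\lambda(1,q,\ldots,q^{N-1})$, where $s_\lambda$ is the Schur polynomial. Its coefficients are nonnegative, so the hook formula \cite[I.3, Example~2]{Macdonald} gives
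\[
|s_\lambda(1,\ldots,q^{N-1})|
\le s_\lambda(1,|q|,|q|^2,\ldots)
=\frac{|q|^{\sum_tt\lambda_{t+1}}}{\prod_{c\in\lambda}(1-|q|^{\operatorname{hook}(c)})}
\le\frac{|q|^{\sum_tt\lambda_{t+1}}}{(1-|q|)^{|\lambda|}}.
\]
If $k\ge N-1-t$, then $(N-1-k)_+\le t$, and hence $|w_{k+1}/w_k|\,|q|^{2t}\le(1-|q|)^2/5$. Apply this $\lambda_{t+1}$ times for each $t$. It follows that the modulus of the term indexed by $\lambda$ is at most $5^{-|\lambda|}$ times that of the term indexed by the empty partition. An integer $m\ge1$ has at most $2^{m-1}$ partitions, and $\sum_{m\ge1}2^{m-1}5^{-m}=1/3$.
\end{proof}

\subsection{Orders at zero and at roots of unity}

Multilinearity in the rows, followed by Laplace expansion, gives
\begin{equation}\label{eq:sum-expansion}
\det\Bigl(\sum_vA^{(v)}\Bigr)=\sum\pm\prod_v\det A^{(v)}[I_v,J_v]
\end{equation}
for any finite sum of square matrices. The sum on the right runs over all decompositions of the rows into disjoint sets $I_v$ and of the columns into disjoint sets $J_v$ with $|I_v|=|J_v|$. Empty sets are allowed.

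\begin{lemma}[Order of a formal moment determinant]\label{lem:order}
Suppose that
\[
A_{ij}=\sum_vy^{\omega(v)+v(i+j)}Z^{(v)}_{ij},
\qquad0\le i,j<N,
\]
where $v$ runs over a set of nonnegative integers, $\omega(v)\in\Z$, and $Z^{(v)}$ is a matrix over $\mathcal R[[y]]$ of rank at most $\kappa_v$. If the sum is infinite, assume that $\omega(v)\to\infty$. Then
\[
\ord_y\det A\ge\min\sum_{t=0}^{N-1}\bigl(2tv_t+\omega(v_t)\bigr).
\]
The minimum is over the sequences $v_0\ge\cdots\ge v_{N-1}$ of indices in which each $v$ occurs at most $\kappa_v$ times.
\end{lemma}

\begin{proof}
By truncation, we may assume that the sum is finite. A nonzero term of \eqref{eq:sum-expansion} has $|I_v|\le\kappa_v$ for all $v$, and its order is at least
\[
\sum_v\Bigl(|I_v|\,\omega(v)+v\sum_{i\in I_v}i+v\sum_{j\in J_v}j\Bigr).
\]
List each $v$ exactly $|I_v|$ times, in nonincreasing order. By the rearrangement inequality, the row contribution and the column contribution are each at least $\sum_ttv_t$.
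\end{proof}

\begin{lemma}[Alternants at a root of unity]\label{lem:alternant}
For any integers $i_1,\ldots,i_m$ and $l_1,\ldots,l_m$, the Laurent polynomial $\det[y^{i_al_c}]_{a,c=1}^m$ vanishes to order at least $\sigma_d(m)$ at every primitive $d$-th root of unity.
\end{lemma}

\begin{proof}
The determinant $\det[x_c^{i_a}]$ is divisible by $\VdM(x_1,\ldots,x_m)$ in the ring of Laurent polynomials. After the substitution $x_c=y^{l_c}$, every pair $l_c\equiv l_{c'}\pmod d$ contributes a vanishing factor. The number of such pairs is smallest when the residues are distributed as evenly as possible, and it then equals $\sigma_d(m)$.
\end{proof}

\subsection{The degree criterion}

The following definition collects the estimates needed in B\'ezivin's method, in the form developed in \cite{KRVZ}.

\begin{definition}[Type of a family]\label{def:type}
Let $Q_N\in\mathcal S$ be given for infinitely many positive integers $N$. The family has \emph{type} $(\delta,\beta,\gamma)$ if the following conditions hold.
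\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The degrees of $Q_N$ in $z$, $z^{-1}$ and $X$ are $O(N^2)$. For each fixed $r\in(0,1)$, one has $|Q_N|\le\e^{O(N^2)}$ on the torus $|y|=r$, $|z|=|X|=1$.
\item $\deg_yQ_N\le\delta N^3+O(N^2)$.
\item $\ord_yQ_N\ge\beta N^3-O(N^2)$.
\item There is a bounded sequence of integers $c_1,c_2,\ldots$, independent of $N$, such that
\[
\ord_{\Phi_d}Q_N\ge e_d(N)\coloneqq\sum_{k\ge1}c_k(N-kd)_+
\quad\text{for all }d\ge1,
\qquad
\gamma=\frac1{\pi^2}\sum_{k\ge1}\frac{c_k}{k^2}.
\]
\end{enumerate}
\end{definition}

\begin{proposition}[Degree criterion]\label{prop:criterion}
Let $(Q_N)$ have type $(\delta,\beta,\gamma)$. Let $b,\alpha,\xi$ belong to a number field $K$, with $|b|>1$ and $\alpha\ne0$. Suppose that, for all large $N$ in the family,
\[
0<|Q_N(b,\alpha,\xi)|\le|b|^{-\tau N^3+O(N^2)},
\]
where $\delta+\tau>0$. Then
\[
(\delta-\beta-\gamma)\,[K:\Q]\,h(b)\ge(\delta+\tau)\log|b|.
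\]
\end{proposition}

\begin{proof}
\textit{Step 1: Removal of the known factors.}
Since $\sum_{d\le x}\varphi(d)\sim3x^2/\pi^2$, for fixed $k$ we have
\[
\sum_d\varphi(d)(N-kd)_+=k\int_0^{N/k}\sum_{d\le x}\varphi(d)\,\mathrm dx\sim\frac{N^3}{\pi^2k^2}.
\]
The left-hand side is always at most $N^3/k^2$. Dominated convergence, and the bound $\sigma_d(N)\le N^2/d$ for $d<N$, give
\begin{equation}\label{eq:cyclotomic-sums}
\sum_d\varphi(d)e_d(N)=\gamma N^3+o(N^3),
\qquad
\sum_d|e_d(N)|=O(N^2\log N).
\end{equation}
Choose integers $\beta_N=\beta N^3+O(N^2)$ with $\beta_N\le\ord_yQ_N$, and integers $a_N=O(N^2)$ that clear the negative powers of $z$. The polynomials $y,\Phi_1,\Phi_2,\ldots$ are monic and pairwise coprime, so Gauss's lemma gives
\[
P_N\coloneqq z^{a_N}y^{-\beta_N}\prod_d\Phi_d^{-e_d(N)}\,Q_N\in\Z[y,z,X].
\]
With $H\coloneqq\delta-\beta-\gamma$, we have $\deg_yP_N\le HN^3+o(N^3)$.

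\textit{Step 2: Size of the coefficients.}
The identity $|\Phi_d(y)|=\prod_{k\mid d}|1-y^k|^{\mu(d/k)}$, where $\mu$ is the M\"obius function, shows that
\begin{equation}\label{eq:cyclotomic-bound}
\bigl|\log|\Phi_d(y)|\bigr|\le-\sum_{k\ge1}\log(1-r^k),
\qquad|y|=r<1,
\end{equation}
uniformly in $d$. By condition (i), \eqref{eq:cyclotomic-sums} and Cauchy's inequality, every coefficient of $P_N$ is at most $r^{-CN^3}\e^{O(N^2\log N)}$ in modulus, with $C$ independent of $r$. The number of coefficients is polynomial in $N$. Letting $N\to\infty$ and then $r\to1$, we find that the sum $\|P_N\|$ of their moduli is $\e^{o(N^3)}$.

\textit{Step 3: The product formula.}
Put $p_N\coloneqq P_N(b,\alpha,\xi)\in K^\times$. Since $|\Phi_d(b)|=|b|^{\varphi(d)}|\Phi_d(q)|$, formulas \eqref{eq:cyclotomic-sums} and \eqref{eq:cyclotomic-bound} give
\[
\log|p_N|\le-(\tau+\beta+\gamma)N^3\log|b|+o(N^3)
=(H-\delta-\tau)N^3\log|b|+o(N^3).
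\]
This is the estimate at the place $w$ defined by $K\subset\C$. At every other place,
\[
\log|p_N|_v\le(\deg_yP_N)\log^+|b|_v+O(N^2)\bigl(\log^+|\alpha|_v+\log^+|\xi|_v\bigr)+\epsilon_v\log\|P_N\|,
\]
where $\epsilon_v=1$ for archimedean $v$ and $\epsilon_v=0$ otherwise. Insert these bounds in $\sum_vn_v\log|p_N|_v=0$, divide by $N^3$, and let $N\to\infty$. The result is
\[
0\le H\,[K:\Q]\,h(b)-n_w(\delta+\tau)\log|b|.
\]
Since $n_w\ge1$, the assertion follows.
\end{proof}

\section{The Tschakaloff system}\label{sec:T}

Write $\langle k\rangle\coloneqq k(k+1)/2$ for $k\in\Z$. The numbers $T_b(\alpha q^k)$, $k\in\Z$, are the moments of the measure with mass $\alpha^lq^{\langle l\rangle}$ at $q^l$, $l\ge0$. They are linked by the equation $T_b(x)=1+qxT_b(qx)$. Accordingly, define formal moments by
\begin{equation}\label{eq:T-recurrence}
u_0\coloneqq X,
\qquad
u_k=z^{-1}y^k(u_{k-1}-1),
\qquad k\in\Z.
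\end{equation}
At $(y,z,X)=(b,\alpha,T_b(\alpha))$ one has $u_k=T_b(\alpha q^k)$. The solution of the recurrence is
\begin{equation}\label{eq:T-moments}
u_k=z^{-k}y^{\langle k\rangle}\times
\begin{cases}
X-\sum_{l=0}^{k-1}z^ly^{-\langle l\rangle},&k\ge0,\\[3pt]
X+\sum_{l=k}^{-1}z^ly^{-\langle l\rangle},&k<0.
\end{cases}
\end{equation}
In both sums $0\le\langle l\rangle\le\langle k\rangle$. Therefore $u_k\in\mathcal R[y]$ and $\deg_yu_k\le\langle k\rangle$ for every $k\in\Z$. Thus moments of negative index introduce no denominators in $y$.

For $N=3n$, consider the shifted moment minor
\begin{equation}\label{eq:QT}
Q_N^{\mathrm T}\coloneqq\det[u_{i+j-n}]_{i,j=0}^{N-1}\in\mathcal R[y].
\end{equation}

\subsection{Arithmetic of the shifted minors}

\begin{proposition}[Type of the Tschakaloff family]\label{prop:T-type}
The family $(Q_N^{\mathrm T})$ has type $(\frac7{18},\frac8{81},\gamma_{\mathrm T})$, where
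\[
\gamma_{\mathrm T}\coloneqq\frac1{\pi^2}\sum_{\substack{k\ge1\\k\not\equiv1\ (\mathrm{mod}\ 3)}}\frac1{k^2}=0.05301\ldots.
\]
\end{proposition}

\begin{proof}
\textit{Step 1: Size and degree.}
By \eqref{eq:T-moments}, each entry of \eqref{eq:QT} is a sum of at most $2N$ monomials with coefficients $\pm1$. Each monomial has degree at most one in $X$ and at most $2N$ in $z^{\pm1}$. This gives condition (i) of Definition~\ref{def:type}.

For a permutation $\varpi$, the sum $\sum_i\langle i+\varpi(i)-n\rangle$ equals $\sum_ii\varpi(i)$ plus a quantity independent of $\varpi$. It is therefore largest at the identity, and
\[
\deg_yQ_N^{\mathrm T}\le\sum_{i=0}^{3n-1}\langle2i-n\rangle=\frac{21}2n^3+O(n^2)=\frac7{18}N^3+O(N^2).
\]

\textit{Step 2: Order at zero.}
Iterating \eqref{eq:T-recurrence} $n$ times gives, for every $k\in\Z$,
\[
u_k=-\sum_{v=1}^{n-1}z^{-v}y^{vk-\binom v2}+z^{-n}y^{nk-\binom n2}(u_{k-n}-1).
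\]
Put $k=i+j-n$. Since $u_{k-n}\in\mathcal R[y]$, Lemma~\ref{lem:order} applies with
\[
1\le v\le n,
\qquad
\omega(v)=-nv-\binom v2,
\qquad
\kappa_1=\cdots=\kappa_{n-1}=1,
\qquad
\kappa_n=N.
\]
Every sequence allowed in that lemma satisfies $\min(n,N-t)\le v_t\le n$. Set
\[
f_t(v)\coloneqq2tv+\omega(v)=(2t-n)v-\binom v2 .
\]
For $t<2n$ we must have $v_t=n$. For $t\ge2n$, the increments $f_t(v+1)-f_t(v)=2t-n-v$ are positive when $v\le n$, so $f_t(v_t)\ge f_t(N-t)$. Consequently,
\begin{equation}\label{eq:T-order}
\ord_yQ_N^{\mathrm T}\ge\sum_{t=0}^{2n-1}f_t(n)+\sum_{v=1}^nf_{3n-v}(v)
=n^3+\frac53n^3+O(n^2)=\frac8{81}N^3+O(N^2).
\end{equation}

\textit{Step 3: Orders at the roots of unity.}
We use \eqref{eq:local-test}. Thus $y=\zeta\e^{\varepsilon}$, and $z,X$ are complex numbers with $0<|z|<1$. Define
\[
\widetilde u_k\coloneqq\sum_{l\ge0}z^ly^{-\langle l\rangle-lk}\in\C[[\varepsilon]].
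\]
The sum converges coefficientwise, because each coefficient of its $l$-th term is bounded by $|z|^l$ times a polynomial in $l$. The sequence $\widetilde u_k$ satisfies the recurrence in \eqref{eq:T-recurrence}. Hence
\[
u_k=\widetilde u_k+(X-\widetilde u_0)z^{-k}y^{\langle k\rangle}.
\]
Let $A+A'$ be the corresponding decomposition of the matrix in \eqref{eq:QT}.

The first matrix has entries
\[
A_{ij}=\sum_{l\ge0}y^{-li}\bigl(z^ly^{nl-\langle l\rangle}\bigr)y^{-lj}.
\]
Truncate this sum and apply the Cauchy--Binet formula. Every minor of size $m$ becomes a $\C[[\varepsilon]]$-linear combination of products of two alternants of size $m$. By Lemma~\ref{lem:alternant}, its order in $\varepsilon$ is at least $2\sigma_d(m)$. This bound passes to the coefficientwise limit.

The matrix $A'$ is obtained from $[y^{ij}]$ by multiplying rows and columns by elements of $\C[[\varepsilon]]$. Its minors of size $m$ therefore have order at least $\sigma_d(m)$. By \eqref{eq:sum-expansion},
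\[
\ord_{\Phi_d}Q_N^{\mathrm T}\ge\min_{0\le m\le N}\bigl(2\sigma_d(m)+\sigma_d(N-m)\bigr).
\]
Finally,
\begin{align*}
2\sigma_d(m)+\sigma_d(N-m)
&=\sum_{k\ge1}\Bigl((m-\lceil k/2\rceil d)_++(N-m-kd)_+\Bigr)\\
&\ge\sum_{k\ge1}(N-\lceil3k/2\rceil d)_+ .
\end{align*}
The numbers $\lceil3k/2\rceil=2,3,5,6,\ldots$ are the positive integers not congruent to $1$ modulo $3$. This proves condition (iv).
\end{proof}

\subsection{The degree bound}

\begin{proposition}[Value of the shifted minors]\label{prop:T-value}
For $|b|>1$, $\alpha\ne0$, and all large $N=3n$,
\[
\bigl|Q_N^{\mathrm T}(b,\alpha,T_b(\alpha))\bigr|=|b|^{-N^3/3+O(N^2)}.
\]
In particular, this value is nonzero.
\end{proposition}

\begin{proof}
The entries are $\sum_kw_kq^{k(i+j)}$ with $w_k=\alpha^kq^{\langle k\rangle-nk}$. We have $w_{k+1}/w_k=\alpha q^{k+1-n}$ and
\[
k+1-n+2(N-1-k)_+\ge N-n=2n .
\]
Thus \eqref{eq:ratio} holds for large $n$. Moreover,
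\[
\sum_{k=0}^{N-1}\bigl(\langle k\rangle-nk\bigr)=\frac{N^3}6-\frac{nN^2}2+O(N^2)=O(N^2).
\]
The result follows from Lemma~\ref{lem:dominant} and \eqref{eq:V-size}.
\end{proof}

\begin{theorem}[Tschakaloff values are not cubic]\label{thm:T}
Let $|b|>1$ and $\alpha\ne0$. If a number field $K$ contains $b$, $\alpha$ and $T_b(\alpha)$, then
\[
[K:\Q]\,h(b)\ge\rho_{\mathrm T}\log|b|,
\qquad
\rho_{\mathrm T}\coloneqq\frac{117}{47-162\gamma_{\mathrm T}}=3.0459\ldots.
\]
In particular, if $b$ is a rational integer, then $[K:\Q]\ge4$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:T-type} and~\ref{prop:T-value}, we may apply Proposition~\ref{prop:criterion} with
\[
\delta+\tau=\frac7{18}+\frac13=\frac{13}{18},
\qquad
\delta-\beta-\gamma=\frac{47}{162}-\gamma_{\mathrm T}>0.
\]
This gives the inequality. If $b\in\Z$, then $h(b)=\log|b|$, so it remains to check that $\rho_{\mathrm T}>3$. This is equivalent to $\gamma_{\mathrm T}>4/81$. The multiples of $3$ contribute $1/54$ to $\gamma_{\mathrm T}$, and $\pi^2<10$. Hence
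\[
\gamma_{\mathrm T}>\frac1{54}+\frac1{10}\Bigl(\frac14+\frac1{25}+\frac1{64}+\frac1{121}\Bigr)>0.0499>\frac4{81}.\qedhere
\]
\end{proof}

\begin{remark}[The unshifted determinant]
The determinant of \cite{Bezivin98,Choulet,KRVZ} is, up to normalization, $\det[u_{i+j}]$. Its constants are $\delta=2/3$, $\beta=5/24$, $\gamma=\gamma_{\mathrm T}$ and $\tau=1/2$. They give $2.878\ldots$ in place of $\rho_{\mathrm T}$, which corresponds to the ranges of rational bases in \cite{KRVZ}. The negative shift lowers $\delta$, $\beta$ and $\tau$ but preserves the cyclotomic factor. That factor then removes a larger share of the degree.
\end{remark}

\section{The \texorpdfstring{$q$}{q}-logarithmic system}\label{sec:L}

Directly from \eqref{eq:functions},
\begin{equation}\label{eq:L-identities}
L_b(\alpha)=\frac{\alpha}{b-\alpha}+L_b(q\alpha),
\qquad
L_b(\alpha)=\sum_{k\ge1}\frac{\alpha^k}{b^k-1}\quad\text{for }|\alpha|<|b|.
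\end{equation}
We pair the power vector $[1,x,\ldots,x^{N-1}]$ with the weights $x/(b^j-x)$, $0\le j<N$. The underlying measure has mass $\alpha^k$ at $q^k$, $k\ge1$.

To define the formal moments, put
\[
\phi_l\coloneqq\frac z{y^l-z},
\qquad
X_j\coloneqq z^{-j}\Bigl(X-\sum_{k=1}^j\frac{z^k}{y^k-1}\Bigr),
\qquad
D(x)\coloneqq\prod_{j=0}^{N-1}(y^j-x).
\]
The functions $x^l$, $l\ge1$, and $x/(y^j-x)$, $0\le j<N$, form a basis over $\Q(y)$ of the space of all functions $xP(x)/D(x)$ with $P$ a polynomial. Define a linear functional $\mathscr L$ on this space by
\[
\mathscr L(x^l)\coloneqq\phi_l,
\qquad
\mathscr L\Bigl(\frac x{y^j-x}\Bigr)\coloneqq X_j .
\]
If $0<|\alpha|<1$, then checking on the basis with \eqref{eq:L-identities} shows that
\begin{equation}\label{eq:L-true}
\mathscr L(f)=\sum_{k\ge1}\alpha^kf(q^k)
\qquad\text{at }(y,z,X)=(b,\alpha,L_b(\alpha)).
\end{equation}
The identity $x^{i+1}/(y^j-x)=y^jx^i/(y^j-x)-x^i$ gives the mixed moments
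\begin{equation}\label{eq:L-moments}
M_{ij}\coloneqq\mathscr L\Bigl(\frac{x^{i+1}}{y^j-x}\Bigr)
=y^{ij}\Bigl(X_j-\sum_{l=1}^i\phi_l\,y^{-lj}\Bigr),
\qquad0\le i,j<N.
\end{equation}
After multiplication by $\prod_{l=1}^i(y^l-z)$, row $i$ has entries in $\mathcal S$. Therefore
\begin{equation}\label{eq:QL}
Q_N^{\mathrm L}\coloneqq\prod_{l=1}^{N-1}(y^l-z)^{N-l}\,\det M\in\mathcal S .
\end{equation}

\subsection{Reduction to a common denominator}

Set
\[
D_j\coloneqq\prod_{\substack{0\le l<N\\l\ne j}}(y^l-y^j),
\qquad
m_k\coloneqq\mathscr L\Bigl(\frac{x^{k+1}}{D(x)}\Bigr),
\qquad0\le j<N,\quad k\ge0 .
\]

\begin{proposition}[Factorization of the mixed moment determinant]\label{prop:L-factor}
One has
\begin{equation}\label{eq:L-factor}
\det M=\pm V_N(y)\det[m_{i+j}]_{i,j=0}^{N-1}.
\end{equation}
Moreover, there are $Y_0,\ldots,Y_{N-1}\in\mathcal R[[y]]$, independent of $k$, such that
\begin{equation}\label{eq:L-reciprocal}
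m_k=\sum_{v=0}^{N-1}\frac{y^{vk}}{D_v}\bigl(z^{-v}k+Y_v\bigr)
-\sum_{v\ge N}z^{-v}\frac{y^{v(k+1)}}{D(y^v)}
\end{equation}
as formal Laurent series in $y$.
\end{proposition}

\begin{proof}
Write $D(x)/(y^j-x)=\sum_{l=0}^{N-1}C_{lj}x^l$. Then $M_{ij}=\sum_lm_{i+l}C_{lj}$. Evaluation at $x=1,y,\ldots,y^{N-1}$ shows that the Vandermonde matrix of these nodes, multiplied by $C$, is $\operatorname{diag}(D_j)$. Since $\prod_jD_j=\pm V_N(y)^2$, we obtain $\det C=\pm V_N(y)$. This proves \eqref{eq:L-factor}.

For the second identity, take the partial fraction decomposition
\begin{equation}\label{eq:partial-fractions}
\frac{x^k}{D(x)}=\Pi_k(x)+\sum_{j=0}^{N-1}\frac{y^{jk}}{D_j}\,\frac1{y^j-x},
\end{equation}
where $\Pi_k$ is a polynomial. Since $\phi_l=-\sum_{v\ge0}z^{-v}y^{vl}$ in $\mathcal R[[y]]$ for $l\ge1$, it follows that
\begin{equation}\label{eq:mk-first}
m_k=\sum_{j=0}^{N-1}\frac{y^{jk}}{D_j}X_j-\sum_{v\ge0}z^{-v}y^v\Pi_k(y^v).
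\end{equation}
For $j\ne v$, put $\eta_{jv}\coloneqq y^v/(y^j-y^v)\in\Z[[y]]$. Let $x\to y^v$ in \eqref{eq:partial-fractions}. When $v<N$, the two singular terms combine into minus the derivative of $x^k(y^v-x)/D(x)$ at $y^v$. With $j$ running over $\{0,\ldots,N-1\}\setminus\{v\}$, the result is
\[
y^v\Pi_k(y^v)=-\sum_j\eta_{jv}\frac{y^{jk}}{D_j}+
\begin{cases}
-\dfrac{y^{vk}}{D_v}\Bigl(k+\sum_j\eta_{jv}\Bigr),&v<N,\\[10pt]
\dfrac{y^{v(k+1)}}{D(y^v)},&v\ge N.
\end{cases}
\]
Substitute this in \eqref{eq:mk-first} and collect the multiples of $y^{jk}/D_j$. The resulting sums over $v$ converge in $\mathcal R[[y]]$, because $\ord_y\eta_{jv}=v-j$ for $v>j$. Since also $X_j\in\mathcal R[[y]]$, we obtain \eqref{eq:L-reciprocal}.
\end{proof}

\subsection{Arithmetic of the mixed determinants}

\begin{proposition}[Type of the $q$-logarithmic family]\label{prop:L-type}
The family $(Q_N^{\mathrm L})$ has type $\bigl(\frac12,\frac19,\frac16-\frac7{4\pi^2}\bigr)$.
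\end{proposition}

\begin{proof}
\textit{Step 1: Size and degree.}
On the torus $|y|=r$, $|z|=|X|=1$, the entries \eqref{eq:L-moments} are $O(N)$, and the product in \eqref{eq:QL} is at most $2^{N^2}$. After the rows have been multiplied as above, each entry has degree $O(N)$ in $z^{\pm1}$ and degree one in $X$. This gives condition (i).

We have $\deg_yM_{ij}\le ij$. By the rearrangement inequality,
\[
\deg_yQ_N^{\mathrm L}\le\sum_{l=1}^{N-1}l(N-l)+\sum_{i=0}^{N-1}i^2=\frac{N^3}2+O(N^2).
\]

\textit{Step 2: Order at zero.}
Put
\[
\omega(v)\coloneqq v-\sum_{j=0}^{N-1}\min(j,v).
\]
Both $1/D_v$, for $v<N$, and $y^v/D(y^v)$, for $v\ge N$, belong to $y^{\omega(v)}\Z[[y]]$. The matrix $[z^{-v}(i+j)+Y_v]$ has rank at most two. By \eqref{eq:L-reciprocal}, Lemma~\ref{lem:order} applies to $[m_{i+j}]$ with $\kappa_v=2$ for all $v\ge0$.

In a sequence allowed in that lemma, the $N-t$ entries $v_t,\ldots,v_{N-1}$ lie in $[0,v_t]$. Hence $v_t\ge(N-t)/2-1$, and the same bound holds for $\bar v_t\coloneqq\min(v_t,N)$. We have $\omega(v)\ge v^2/2-Nv$ for $v\le N$, and $\omega$ is increasing for $v\ge N$. Therefore
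\begin{align*}
2tv_t+\omega(v_t)
&\ge\tfrac12(\bar v_t-N+2t)^2-\tfrac12(N-2t)^2\\
&\ge\tfrac18\bigl((3t-N-2)_+\bigr)^2-\tfrac12(N-2t)^2 .
\end{align*}
Summation over $0\le t<N$ gives
\[
\ord_y\det[m_{i+j}]\ge\frac{N^3}9-\frac{N^3}6-O(N^2).
\]
Now $\ord_yV_N(y)=\binom N3$, and the factors $y^l-z$ are units of $\mathcal R[[y]]$. Thus \eqref{eq:L-factor} yields $\ord_yQ_N^{\mathrm L}\ge N^3/9-O(N^2)$.

\textit{Step 3: Orders at the roots of unity.}
As in \eqref{eq:local-test}, put $y=\zeta\e^{\varepsilon}$ and fix $z,X\in\C$ with $0<|z|<1$. The factors $y^l-z$ are units of $\C[[\varepsilon]]$. The quantity $X_j$ is regular for $j<d$ and has at most a simple pole otherwise. Counting columns gives
\begin{equation}\label{eq:L-columns}
\ord_{\Phi_d}Q_N^{\mathrm L}\ge-(N-d)_+ .
\end{equation}

A second bound comes from the rows. Call a sequence $f(i)=\sum_{a\ge0}f_a(i)\varepsilon^a$, $i\ge0$, \emph{tame} if the restriction of $f_a$ to each residue class modulo $d$ is a polynomial in $i$ of degree at most $a$. Sums and products of tame sequences are tame. If $f$ is tame, then so is $i\mapsto\varepsilon\sum_{l=1}^if(l)$, because summation raises these degrees by at most one.

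On each residue class, the sequences $y^{ij}$, $y^{-ij}$ and $\phi_i$ are power series in $\varepsilon i$. They are therefore tame, as is the constant sequence $\varepsilon X_j$. By \eqref{eq:L-moments}, the sequence $i\mapsto\varepsilon M_{ij}$ is tame for every $j$.

For each $i$, put $a=\lfloor i/d\rfloor$ and replace row $i$ of $M$ by
\[
\sum_{l=0}^a(-1)^l\binom al M_{i-ld,\,j},
\qquad0\le j<N.
\]
This is multiplication by a unitriangular matrix. An $a$-th difference annihilates polynomials of degree less than $a$, so the new row has order at least $a-1$ in $\varepsilon$. Hence
\begin{equation}\label{eq:L-rows}
\ord_{\Phi_d}Q_N^{\mathrm L}\ge\sigma_d(N)-N .
\end{equation}

Take $c_1=-1$, $c_2=2$, and $c_k=1$ for $k\ge3$. Then $e_d(N)$ equals the right-hand side of \eqref{eq:L-columns} when $N\le2d$, and that of \eqref{eq:L-rows} when $N\ge2d$. Since $\sum_kc_k/k^2=\pi^2/6-7/4$, condition (iv) follows.
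\end{proof}

\subsection{The degree bound}

\begin{proposition}[Value of the mixed determinants]\label{prop:L-value}
If $|b|>1$ and $0<|\alpha|\le(1-|q|)^3/10$, then
\[
\bigl|Q_N^{\mathrm L}(b,\alpha,L_b(\alpha))\bigr|=|b|^{-N^3/3+O(N^2)}.
\]
In particular, this value is nonzero.
\end{proposition}

\begin{proof}
At $y=b$ we have $D(x)=b^{\binom N2}(x;q)_N$. By \eqref{eq:L-true},
\[
m_{i+j}=q^{i+j}\sum_{k\ge0}w_kq^{k(i+j)},
\qquad
w_k=\frac{q^{\binom N2}(\alpha q)^{k+1}}{(q^{k+1};q)_N}.
\]
These weights satisfy \eqref{eq:ratio}, since
\[
\Bigl|\frac{w_{k+1}}{w_k}\Bigr|=|\alpha q|\,\frac{|1-q^{k+1}|}{|1-q^{k+N+1}|}\le\frac{2|\alpha|}{1-|q|}\le\frac{(1-|q|)^2}5 .
\]
The numbers $|(q^{k+1};q)_N|$ are bounded above and away from zero, uniformly in $k$ and $N$. Hence $\prod_{k<N}|w_k|=|b|^{-N^3/2+O(N^2)}$. Lemma~\ref{lem:dominant} and \eqref{eq:V-size} give
\[
|\det[m_{i+j}]|=|b|^{-5N^3/6+O(N^2)}.
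\]
The factor $V_N(b)$ in \eqref{eq:L-factor} has modulus $|b|^{N^3/3+O(N^2)}$. The product in \eqref{eq:QL} has modulus $|b|^{N^3/6+O(N^2)}$. Multiplying the three estimates proves the proposition.
\end{proof}

\begin{theorem}[$q$-logarithm values are not quadratic]\label{thm:L}
Let $|b|>1$ and $\alpha\notin\{0,b,b^2,\ldots\}$. If a number field $K$ contains $b$, $\alpha$ and $L_b(\alpha)$, then
\[
[K:\Q]\,h(b)\ge\rho_{\mathrm L}\log|b|,
\qquad
\rho_{\mathrm L}\coloneqq\frac{30\pi^2}{8\pi^2+63}=2.0857\ldots.
\]
In particular, if $b$ is a rational integer, then $[K:\Q]\ge3$.
\end{theorem}

\begin{proof}
By the first identity in \eqref{eq:L-identities}, the hypotheses remain true when $\alpha$ is replaced by $q\alpha$. We may therefore assume that $|\alpha|\le(1-|q|)^3/10$. By Propositions~\ref{prop:L-type} and~\ref{prop:L-value}, Proposition~\ref{prop:criterion} applies with
\[
\delta+\tau=\frac56,
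\qquad
\delta-\beta-\gamma=\frac29+\frac7{4\pi^2}.
\]
The quotient of these numbers is $\rho_{\mathrm L}$. The inequality $\rho_{\mathrm L}>2$ is equivalent to $\pi>3$.
\end{proof}

\section{Specializations}\label{sec:special}

\subsection{Integer bases}

\begin{corollary}[Partial theta series and Borwein's series]
Let $b$ be an integer with $|b|\ge2$, and let $\alpha\in\Q^\times$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $P$ is an integer-valued quadratic polynomial with positive leading coefficient, then $\sum_{k\ge0}\alpha^kb^{-P(k)}$ is not algebraic of degree at most three.
\item If $\alpha\notin\{b,b^2,\ldots\}$, then $\sum_{k\ge1}1/(b^k-\alpha)$ is not algebraic of degree at most two. In particular, the Erd\H{o}s--Borwein constant is not quadratic.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $P(k)=a_2\langle k\rangle+a_1k+a_0$ with integers $a_0,a_1$ and $a_2\ge1$. The first series is $b^{-a_0}T_{b^{a_2}}(\alpha b^{-a_1})$, and the second is $L_b(\alpha)/\alpha$. Apply Theorems~\ref{thm:T} and~\ref{thm:L}.
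\end{proof}

\subsection{The Fibonacci specialization}

Let $F_1=F_2=1$ and $F_{k+2}=F_{k+1}+F_k$, and put $g\coloneqq(1+\sqrt5)/2$.

\begin{corollary}[Reciprocal Fibonacci sums]
Let $t\in\Q(\sqrt5)$ with $0<|t|<g$. Then $\sum_{k\ge1}t^k/F_k$ is not algebraic of degree at most two over $\Q(\sqrt5)$. In particular, the reciprocal Fibonacci constant is not quadratic over $\Q$.
\end{corollary}

\begin{proof}
Take $b=-g^2$. Binet's formula gives $1/F_k=\sqrt5\,(-g)^k/(b^k-1)$, so the sum equals $\sqrt5\,L_b(-gt)$. The number $b$ is a unit with conjugate $-g^{-2}$, and hence $h(b)=\frac12\log|b|$. By Theorem~\ref{thm:L}, a number field containing $\sqrt5$ and the sum has degree at least $2\rho_{\mathrm L}>4$ over $\Q$.
\end{proof}

\subsection{Rational bases}

\begin{corollary}[Irrationality at rational bases]
Let $b=r/s$ with coprime integers $|r|>s\ge1$, and let $\alpha\in\Q^\times$. Then $T_b(\alpha)$ is irrational if
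\[
\frac{\log s}{\log|r|}<1-\frac1{\rho_{\mathrm T}}=0.6716\ldots.
\]
For $\alpha\notin\{b,b^2,\ldots\}$, the number $L_b(\alpha)$ is irrational if
\[
\frac{\log s}{\log|r|}<1-\frac1{\rho_{\mathrm L}}=\frac{11}{15}-\frac{21}{10\pi^2}=0.5205\ldots.
\]
In particular, Chowla's conjecture holds whenever $r>s^2$.
\end{corollary}

\begin{proof}
Take $K=\Q$ in Theorems~\ref{thm:T} and~\ref{thm:L}, and use $h(b)=\log|r|$ and $\log|b|=\log|r|-\log s$.
\end{proof}

For $L_b(1)$, the range obtained in \cite{BV} is $\log s/\log|r|<\frac12-\frac1{\pi^2}=0.3986\ldots$. The bases $5/2$, $10/3$ and $17/4$ lie outside that range and are covered by the corollary.

\subsection{Two exact examples}

Take $y=2$ and $z=1$. The Tschakaloff moments $u_{-1},\ldots,u_3$ are
\[
X+1,\qquad X,\qquad2X-2,\qquad8X-12,\qquad64X-104,
\]
and
\[
Q_3^{\mathrm T}(2,1,X)=8\,(3X^3-4X^2-7X+9).
\]
The factor $8$ agrees with \eqref{eq:T-order}, whose finite sums add up to $3$ when $n=1$. At $T_2(1)=1.6416325\ldots$, the cubic polynomial takes the value $0.00113\ldots$. For the $q$-logarithm,
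\[
Q_2^{\mathrm L}(2,1,X)=\det\begin{bmatrix}X&X-1\\X-1&2X-3\end{bmatrix}=X^2-X-1,
\]
which takes the value $-0.0252\ldots$ at $L_2(1)=1.606695\ldots$. These examples only illustrate the construction and are not used in the proofs.

\section{Conclusions}

For integer bases and nonzero rational arguments, we have excluded algebraic degree three for the Tschakaloff function and degree two for the $q$-logarithm. In each case one Vandermonde term determines the size of a moment determinant and shows that it is nonzero. The orders at zero and at the roots of unity then control the integer polynomial obtained from it.

Transcendence remains open, and the constants $\rho_{\mathrm T}<4$ and $\rho_{\mathrm L}<3$ do not exclude the next degrees. Chowla's conjecture is proved only in the range stated above. The base $3/2$ would require a constant larger than $\log3/\log(3/2)=2.709\ldots$ in Theorem~\ref{thm:L} at $\alpha=1$. Proposition~\ref{prop:criterion} applies to any family of determinants, so further progress by this method depends on finding families with a larger quotient $(\delta+\tau)/(\delta-\beta-\gamma)$.

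\end{document}
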